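\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,enumitem}

\newcommand{\g}{\mathfrak g}
\newcommand{\uu}{\mathfrak u}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textup{(\roman*)},itemsep=3pt,topsep=3pt}
\begin{document}

\title[Effective equidistribution for epimorphic subgroups]{Effective equidistribution for epimorphic subgroups of simple algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

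\begin{abstract}
A subgroup $H$ of an algebraic group $G$ is epimorphic if morphisms out of $G$ are determined by their restrictions to $H$. Let $G$ be simple and simply connected over a local field $K$ of any characteristic, let $\Gamma$ be any lattice in $G(K)$, and let $H=SU$ be a split solvable epimorphic subgroup. We prove that expanding translates of $U(K)$-orbits equidistribute in $G(K)/\Gamma$ at a polynomial rate, from every starting point. (A condition on the Lie algebra is imposed when $G$ has a special isogeny.) As an application we count the rational curves on $G/H$ over a finite field, with a power saving.
\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a closed subgroup of a connected linear algebraic group $G$. One calls $H$ \emph{epimorphic} if two morphisms of algebraic groups with source $G$ are equal as soon as they agree on $H$. By a theorem of Bien and Borel \cite{BB}, it is the same to ask that every regular function on $G/H$ be constant.

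Such subgroups can be very small. The minimal ones are solvable, and a complex simple group contains one of dimension at most three \cite{BB}. In positive characteristic Testerman and Thomas \cite{TT} found one of dimension at most five, following the rank two case \cite{SimTe}. Nevertheless, over the real numbers an epimorphic subgroup acts on homogeneous spaces of finite volume much as the whole group does. Mozes \cite{Mozes} proved this for invariant measures, and Weiss \cite{Weiss} and Shah and Weiss \cite{SW} for orbit closures and equidistribution. Their proofs rest on Ratner's theorems \cite{Ratner}, so they give no rate and are confined to characteristic zero. Our main result gives a polynomial rate on quotients of $G$, over every local field.

Let $K$ be a local field of characteristic $p\geq 0$ and let $G$ be a simple, simply connected $K$-group with Lie algebra $L(G)$. Let $\Gamma$ be a lattice in $G(K)$, and let $m$ be the invariant probability measure on $X=G(K)/\Gamma$. Let $H=SU\leq G$ be a connected $K$-split solvable subgroup, with split maximal torus $S$ and unipotent radical $U$. Put
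\[ V=\textstyle\bigwedge L(G)\big/\big(\bigwedge L(G)\big)^G . \]
We call a cocharacter $\delta$ of $S$ \emph{expanding} if $\langle\chi,\delta\rangle>0$ for every character $\chi$ by which $H$ acts on a line in $V$. Let $U^+\leq U$ be the connected subgroup corresponding to the positive weights of $\delta$, and consider the condition
\begin{equation}\label{star}
L(U^+)\text{ lies in no proper $G$-submodule of }L(G). \tag{$*$}
\end{equation}
Below, $\|\cdot\|$ is a Lipschitz norm and $\hgt(x)\geq1$ measures how far $x$ lies in the cusps of $X$. Both are defined in Section~\ref{sec:notation}.

\begin{theorem}\label{main}
Suppose that $H$ is epimorphic in $G$.
\begin{enumerate}
\item Expanding cocharacters exist. They all satisfy \eqref{star}, except possibly when $(G,p)$ is $(B_l,2)$, $(C_l,2)$, $(F_4,2)$ or $(G_2,3)$.
\item Let $\delta$ be expanding and satisfy \eqref{star}, and let $Q\subset U(K)$ be compact. There are $C,\kappa>0$ such that
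\[ \left|\int_{U(K)}\varphi(u)f(\delta(t)ux)\,du-\int_{U(K)}\varphi\,du\int_Xf\,dm\right|\leq C\hgt(x)\,\|\varphi\|\,\|f\|\,|t|^{-\kappa} \]
for all $x\in X$, all $t\in K$ with $|t|\geq1$, all bounded Lipschitz functions $f$ on $X$ and all Lipschitz functions $\varphi$ supported in $Q$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
In the situation of Theorem \textup{\ref{main}(ii)}, every $H(K)$-orbit in $X$ is dense, and $m$ is the only $H(K)$-invariant probability measure. If $X$ is compact then $U(K)$ is uniquely ergodic on $X$, and its orbits equidistribute at a uniform polynomial rate.
\end{corollary}

For example, in the split real group $E_8$ one may take $U$ to be two-dimensional, generated by a regular unipotent one-parameter group and the highest root group (see the constructions in \cite{BB,TT}). In positive characteristic, outside the four cases in (i), the theorem of \cite{TT} provides groups $U$ of dimension at most four in every split $G$, once $K$ contains a finite field over which they are defined and the corresponding $H$ is split.

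The hypothesis on $H$ cannot be dropped. Suppose that $G$ and $H$ are defined over $\mathbb Q$ and $\Gamma=G(\mathbb Z)$, or that they are defined over $\F_q$ and $\Gamma=G(\F_q[z])$. If $H$ is not epimorphic, some nonconstant $H$-invariant regular function takes a discrete set of values on $H(K)\Gamma$, so this orbit is not dense (cf.\ \cite{Weiss}).

When $U$ is horospherical, polynomial rates follow from mixing; see Kleinbock and Margulis \cite{KM} and Shi \cite{Shi}. For other unipotent subgroups of simple groups, the polynomial equidistribution theorems known to us concern particular families of real groups and arithmetic lattices, as in the work of Lindenstrauss, Mohammadi and Wang \cite{LMW}, Yang \cite{Yang} and Lin \cite{Lin}. Those results allow for intermediate closed orbits, and Theorem \ref{main} does not contain them. In positive characteristic, invariant measures have been classified for semisimple groups in large characteristic \cite{EG}, for horospherical groups \cite{Moh}, and by Mohammadi and Salehi Golsefidy for a class of solvable groups \cite{MSG}. These classifications give no rate, and we do not use them.

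Epimorphic subgroups also arise in algebraic geometry, where Bien, Borel and Koll\'ar \cite{BBK} constructed complete rational curves on $G/H$ for subgroups of a special form. Over a finite field Theorem~\ref{main} counts such curves. The degree of a morphism $\mathbb P^1\to G/H$ is a cocharacter of $S$ (see Section~\ref{sec:count}).

\begin{theorem}\label{count}
Let $G$ be a simple, simply connected $\F_q$-group and let $H=SU$ be an $\F_q$-split connected solvable epimorphic subgroup. Let $\delta$ be expanding and satisfy \eqref{star}, and let $\rho$ be the sum of the weights of $S$ on $L(U)$. There are $c,\kappa>0$ such that the number of $\F_q$-morphisms $\mathbb P^1\to G/H$ of degree $n\delta$ is
\[ c\,q^{n\langle\rho,\delta\rangle}\big(1+O(q^{-\kappa n})\big)\qquad(n\to\infty). \]
\end{theorem}

\section{Preliminaries}

\subsection{Notation}\label{sec:notation}

Algebraic groups are smooth, and simple means absolutely almost simple. Modules for algebraic groups are taken over an algebraic closure $\bar K$. We put $d=\dim G$ and write $\g$ and $\uu$ for the $K$-points of $L(G)$ and $L(U^+)$.

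Fix a faithful representation of $G$ over $K$ and an operator norm. Put
\[ \Omega(r)=\{g\in G(K):\|g-1\|\leq r\},\qquad\Omega=\Omega(1),\qquad\hgt(x)=m(\Omega x)^{-1}. \]
For a real function $f$ on $X$ let
\[ \|f\|=\sup|f|+\sup_{x,\ g\neq1}\frac{|f(gx)-f(x)|}{\|g-1\|}. \]
The function $x\mapsto f(gx)$ has norm at most $\|g\|\,\|g^{-1}\|\,\|f\|$. The same formula, with $g,x\in U(K)$, defines $\|\varphi\|$.

A compact set is covered by finitely many left translates of $\Omega$, so $\hgt(gx)\ll\hgt(x)$ for $g$ in a compact set. We also have:
\begin{equation}\label{eq:density}
\text{if a random $\xi\in\Omega$ has density at most $M$, then $\xi x$ has density $O(M\hgt(x))$.}
\end{equation}
Indeed, let $k$ be the number of elements of $\Omega^{-1}\Omega$ fixing $x$. The density of $\xi x$ is $O(Mk)$. The orbit map on $\Omega\Omega^{-1}\Omega$ covers $\Omega x$ at least $k$ times, so $k\,m(\Omega x)\ll1$.

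We write $\sH$ for Shannon entropy, $I$ for mutual information and $D(\cdot\,\|\,\cdot)$ for relative entropy. The differential entropy $h$ is taken with respect to Haar measure on the unimodular group $G(K)$, or with respect to $m$ on $X$. We use the chain rules, the data processing inequality and Pinsker's inequality freely; see \cite{Gray}.

\subsection{Expanding cocharacters}

Given a cocharacter $\delta$ of $S$, the group $U^+$ consists of those $u\in U$ for which $\delta(t)u\delta(t)^{-1}\to1$ as $t\to0$. Let $P$ consist of those $u\in U$ for which $\delta(t)u\delta(t)^{-1}$ has a limit as $t\to\infty$. These are connected $K$-subgroups, $U^+$ is split, and multiplication $P\times U^+\to U$ is an isomorphism of varieties \cite[Section~2.1]{CGP}. For $u\in U^+(K)$ the matrix $u-1$ involves only positive weights, so
\begin{equation}\label{eq:contract}
\|\delta(t)^{-1}u\delta(t)-1\|\ll|t|^{-1}\|u-1\|\qquad(|t|\geq1).
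\end{equation}

Cones of expanding elements go back to \cite{Weiss,SW}; see also \cite{Shi,PSS}. The next lemma is a stability property of $L(G)$. In characteristic zero, Petukhov \cite{Pet} related epimorphic subgroups to stability.

\begin{lem}\label{lem:stable}
Let $\delta$ be expanding. If a subspace $W\subset L(G)$ is stable under $\delta(\mathbb G_m)U^+$ but not under $G$, then the sum of the $\delta$-weights on $W$ is positive.
\end{lem}

\begin{proof}
A generator of $\bigwedge^{\dim W}W$ has nonzero image $v\in V$. It is fixed by $U^+$, and its weight is the sum in question. Suppose that $v$ lies in the sum $V_{\leq0}$ of the nonpositive weight spaces. Then $Hv=SPv\subset V_{\leq0}$. By the Lie--Kolchin theorem the span of $Hv$ contains an $H$-stable line, which contradicts the definition of an expanding cocharacter.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{main}(i)}]
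As $G$ is perfect, $V^G=0$. Let $\chi_1,\dots,\chi_k$ be the characters by which $H$ acts on lines in $V$. Taking matrix coefficients, we obtain nonconstant regular functions $f_i$ on $G$ with $f_i(gg')=\chi_i(g')f_i(g)$ for $g'\in H$. Suppose that $\sum n_i\chi_i=0$ with nonnegative integers $n_i$, not all zero. Then $\prod f_i^{n_i}$ is a regular function on $G/H$, hence a nonzero constant. This is impossible, since the units of $\bar K[G]$ are constant. So the $\chi_i$ lie in a rational open half-space, and an expanding $\delta$ exists.

Any expanding $\delta$ is nontrivial, so $L(G)$ contains a line of negative weight. By Lemma~\ref{lem:stable} this line is not $U^+$-stable, whence $U^+\neq1$. Outside the four listed cases, every proper $G$-submodule of $L(G)$ lies in the centre, on which $G$ acts trivially \cite{Hiss}. Since $L(U^+)$ has positive weights, \eqref{star} follows.
\end{proof}

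From now on $\delta$ is expanding and satisfies \eqref{star}. We fix a compact neighbourhood $U_1$ of $1$ in $U^+(K)$, as small as required in Section \ref{sec:lie}, and let $\lambda$ be Haar measure on $U_1$, normalised to have mass one.

\subsection{General strategy and proof of Theorem \ref{main}}

Our main tool says that an expanding translate spends little time in any set which has a thin neighbourhood of small measure.

\begin{prop}\label{prop:tool}
Let $\eta>0$ and let $Q\subset U^+(K)$ be compact. There are $C>0$ and $\theta\in(0,1]$ such that for all $x\in X$, all $|t|\geq1$ and all closed $E\subset X$, the set $\{u\in Q:\delta(t)ux\in E\}$ has Haar measure at most
\[ C\Big(|t|^{\eta}\,\hgt(x)\;m\big(\Omega(|t|^{-1/d})E\big)\Big)^{\theta}. \]
\end{prop}

We prove this in Sections \ref{sec:lie} and \ref{sec:space}. The translate is written as a random walk, and we show that at each step the entropy present at one scale passes to a finer scale.

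The plan of first reaching high dimension and then applying a spectral gap is that of \cite{LMW,BH1}. Submodular inequalities are used for this purpose by B\'enard and He \cite{BH1,BH2} and by Lin \cite{Lin}. In those papers such inequalities preserve dimension, and the gain comes from Bourgain's projection theorem. Here the gain comes from the strict inequality in Lemma \ref{lem:stable}. We need no sum-product theorem, closing lemma or non-divergence estimate, and this is why the field and the lattice can be arbitrary.

The spectral input is the following standard fact.

\begin{lem}\label{lem:mixing}
There is $\kappa_0>0$ such that $\big|\int f(gx)f(x)\,dm(x)\big|\ll\|g\|^{-\kappa_0}\|f\|^2$ whenever $\int f\,dm=0$.
\end{lem}

\begin{proof}
The group $G$ is $K$-isotropic, and $L^2_0(X)$ has no almost invariant vectors \cite[Theorem~1]{BL}. Hence some tensor power of $L^2_0(X)$ is tempered; see \cite[Section~5.1]{GN}. By \cite{CHH}, matrix coefficients of vectors that are smooth under a maximal compact subgroup decay like a fixed power $\|g\|^{-\kappa_1}$. Smoothing $f$ over $\Omega(r)$ changes it by at most $r\|f\|$, and gives the bound $O\big((r+r^{-O(1)}\|g\|^{-\kappa_1})\|f\|^2\big)$. Take $r$ to be a small negative power of $\|g\|$.
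\end{proof}

We now deduce the main theorem. This last step follows Venkatesh \cite{Ven} and B\'enard, He and Zhang \cite{BHZ}.

\begin{proof}[Proof of Theorem \textup{\ref{main}(ii)}]
Haar measure on $U(K)=P(K)U^+(K)$ is a product of Haar measures. For $u$ in a compact subset of $P(K)$ and $|t|\geq1$, the elements $\delta(t)u\delta(t)^{-1}$ stay in a compact set and can be absorbed into $f$. So it suffices to prove the estimate with $U^+$ in place of $U$. We may assume that $\int f\,dm=0$, that $\|f\|=\|\varphi\|=1$ and that $|t|$ is large.

For $|s|\geq1$ put $f_s(y)=\int f(\delta(s)wy)\,d\lambda(w)$. Then $\|f_s\|\ll|s|^\beta$ for some $\beta>0$, and
\[ \int f_s^2\,dm=\iint\Big(\int f\big(\delta(s)ww'^{-1}\delta(s)^{-1}y\big)f(y)\,dm(y)\Big)d\lambda(w)\,d\lambda(w'). \]
The pairs with $\|ww'^{-1}-1\|\leq|s|^{-1/2}$ have measure $O(|s|^{-1/2})$. For the other pairs the conjugate has norm $\gg|s|^{1/2}$, by \eqref{eq:contract}. So Lemma \ref{lem:mixing} gives $\int f_s^2\,dm\ll|s|^{-3\alpha}$ for some $\alpha>0$.

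Choose $\varepsilon>0$ with $\varepsilon(\alpha+\beta)<(1-\varepsilon)/d$, and write $t=st'$ with $|s|\asymp|t|^\varepsilon$. Substitute $\delta(t')^{-1}w\delta(t')u$ for $u$ and average over $w$. By \eqref{eq:contract},
\[ \int\varphi(u)f(\delta(t)ux)\,du=\int\varphi(u)f_s(\delta(t')ux)\,du+O(|t'|^{-1}). \]
Let $E=\{y:|f_s(y)|\geq|s|^{-\alpha}\}$. By the choice of $\varepsilon$ we have $|f_s|\geq|s|^{-\alpha}/2$ on $\Omega(|t'|^{-1/d})E$, so this set has measure $O(|s|^{-\alpha})$. Apply Proposition \ref{prop:tool} with $\eta=\varepsilon\alpha/2$. Splitting the last integral according to whether $\delta(t')ux\in E$, we find that it is
\[ \ll|t|^{-\varepsilon\alpha}+\hgt(x)\,|t|^{-\varepsilon\alpha\theta/2}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\varphi\geq0$ with integral one. Density of orbits is immediate. Integrating the estimate against an $H(K)$-invariant probability measure $\mu$ and using dominated convergence gives $\mu=m$. Replacing $x$ by $\delta(t)^{-1}x$ gives
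\[ \int\varphi(u)f\big(\delta(t)u\delta(t)^{-1}x\big)\,du=\int f\,dm+O\big(\hgt(\delta(t)^{-1}x)\,\|f\|\,|t|^{-\kappa}\big). \]
The left side is an average over $U(K)x$, and $\hgt$ is bounded when $X$ is compact.
\end{proof}

\subsection{Proof of Theorem \ref{count}}\label{sec:count}

Let $A=\F_q[z]$, $\mathcal O=\F_q[[z^{-1}]]$ and $K=\F_q((z^{-1}))$, with $|z|=q$. Then $\Gamma=G(A)$ is a lattice in $G(K)$ \cite{Harder}. As $H$ is split solvable, $H$-torsors over $A$ and over $\mathcal O$ are trivial. Hence the morphisms $\mathbb A^1\to G/H$ correspond to the cosets $\gamma H(A)$ in $\Gamma$, and such a morphism extends to $\mathbb P^1$ exactly when $\gamma$ lies in
\[ G(\mathcal O)H(K)=\bigsqcup_{\nu}G(\mathcal O)\,\nu(z)\,U(K). \]
Here $\nu$ runs over the cocharacters of $S$, and the one that occurs is the \emph{degree} of the morphism. Let $N_n$ be the number of morphisms of degree $n\delta$, and put $a_n=\delta(z^n)$. Since $H(A)=S(\F_q)U(A)$, there are $|S(\F_q)|N_n$ cosets $\gamma U(A)\subset\Gamma$ contained in $G(\mathcal O)a_nU(K)$.

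We have $K=z^{-1}\mathcal O\oplus A$. By induction along a central series, the kernel $U'$ of $U(\mathcal O)\to U(\F_q)$ is a fundamental domain for $U(K)/U(A)$. Give it measure one. The function $f(g\Gamma)=|g\Gamma\cap G(\mathcal O)|$ is bounded and $G(\mathcal O)$-invariant, hence Lipschitz. Unfolding gives
\[ \int_{U'}f(a_nu\Gamma)\,du=\sum_{\gamma\in\Gamma/U(A)}\vol\{u\in U(K):a_nu\gamma^{-1}\in G(\mathcal O)\}=|S(\F_q)|\,N_n\,q^{\dim U-n\langle\rho,\delta\rangle}, \]
because each nonempty set in the sum is a coset of $a_n^{-1}U(\mathcal O)a_n$. By Theorem \ref{main} the left side is $\int f\,dm+O(q^{-\kappa n})$, and $\int f\,dm>0$. \qed

\section{Proof of Proposition \ref{prop:tool}: entropy in the Lie algebra}\label{sec:lie}

Let $\g=\bigoplus_{|w|\leq b}\g_w$ be the grading defined by the cocharacter $d\delta$, where $b\geq1$ is an integer. For $u\in U^+$ and $i\geq0$ put
\[ F_i=\uu+\bigoplus_{w\leq i-b}\g_w,\qquad F_i(u)=\Ad(u^{-1})F_i . \]
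Thus $F_i=\g$ for $i\geq2b$.

A \emph{body} is the closed unit ball of a norm on $\g$, assumed ultrametric if $K$ is nonarchimedean. Sums and intersections of bodies are bodies. For a positive integer $k$ we write $kT$ for the $k$-fold sum $T+\dots+T$, which is $T$ itself in the nonarchimedean case. Fix a body $B$ which is a product of bodies in the spaces $\g_w$. We take $U_1$ so small that $\Ad(u^{\pm1})B\subset2B$ for $u\in U_1$.

Let $\tau\in K$ be a parameter with $|\tau|\geq2$, and put
\[ a=\delta(\tau^d),\qquad B_j=\tau^{-j}B . \]
\emph{From here on, implied constants do not depend on $\tau$, on the parameters $N$ and $R$ introduced below, or on any body or random variable.}

\subsection{Flags in general position}

\begin{lem}\label{lem:generic}
For every subspace $W\subset\g$ and $\lambda$-almost every $u$,
\[ \sum_{i\geq0}\codim\big(W+F_i(u)\big)\leq(b-1)\codim W . \]
\end{lem}

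\begin{proof}
A proper closed subvariety of $U^+$ is $\lambda$-null, so we may work over $\bar K$ with generic $u$. Let $\sigma(W)$ be the generic value of the left side minus the right side. Then
\[ \sigma(W)+\sigma(W')\leq\sigma(W\cap W')+\sigma(W+W'). \]
So the subspaces maximising $\sigma$ are closed under sums, and there is a largest one, $W_0$. The function $\sigma$ is invariant under $\delta(\mathbb G_m)U^+$, hence so is $W_0$.

Put $W_1=W_0+\uu$. If $W_1\neq\g$ then $W_1$ is not $G$-stable, by \eqref{star}. By Lemma \ref{lem:stable} the weights of $d\delta$ on $\g/W_1$ then have sum at most $-d$. In either case their sum is at most $-\codim W_1$. Summing over these weights $w$ with multiplicity, we get
\[ \sum_i\codim\big(W_0+F_i(u)\big)=\sum_i\codim(W_1+F_i)=\sum_w(w+b)\leq(b-1)\codim W_1 . \]
Thus $\sigma(W_0)\leq0$.
\end{proof}

To \emph{uncross} a finite list of subspaces is to replace two members $F,F'$ by $F\cap F'$ and $F+F'$. The proof of the next lemma is modelled on Sturm's inductive means \cite{Sturm}.

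\begin{lem}\label{lem:uncross}
Let $r\geq1$. For almost every $(u_1,\dots,u_r)\in U_1^r$, finitely many uncrossings turn the list $(F_i(u_k))_{0\leq i<2b,\,1\leq k\leq r}$ into a chain with at most $(b-1)r+(b+1)\sqrt{dr}$ members different from $\g$.
\end{lem}

\begin{proof}
We add the flags one at a time, starting from the empty list. Suppose that the first $r-1$ have been turned into a chain $W_0\subset W_1\subset\cdots$, which we extend by copies of $\g$. Choose a basis $v_1,\dots,v_d$ adapted both to this chain and to the flag $(F_i(u_r))_i$. So there are integers $n_k\geq0$ and $0\leq n'_k\leq2b$ with
\[ W_i=\langle v_k:n_k\leq i\rangle,\qquad F_i(u_r)=\langle v_k:n'_k\leq i\rangle . \]
In the combined list, $v_k$ is missing from $n_k+n'_k$ members. Uncrossing two incomparable members preserves these numbers and increases the sum of the squares of the dimensions. We therefore arrive at the chain
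\[ \langle v_k:n_k+n'_k\leq i\rangle=\sum_{i'+i''=i}W_{i'}\cap F_{i''}(u_r). \]
The right side shows that the chains depend measurably on the $u_k$. By Fubini's theorem we may assume that Lemma \ref{lem:generic} holds for $u_r$ and every $W_i$. It says that
\[ \sum_{k\,:\,n_k>i}(n'_k-b+1)\leq0\qquad(i\geq0). \]
Let $z_k$ be the positive part of $n_k-(b-1)(r-1)$, and $z'_k$ that of $n_k+n'_k-(b-1)r$. Summing over $i\geq(b-1)(r-1)$ gives $\sum_kz_k(n'_k-b+1)\leq0$. Hence
\[ \sum_kz_k'^2\leq\sum_k(z_k+n'_k-b+1)^2\leq\sum_kz_k^2+d(b+1)^2 . \]
By induction $\sum z_k'^2\leq rd(b+1)^2$. The new chain has $\max_k(n_k+n'_k)$ members different from $\g$, and the lemma follows.
\end{proof}

\subsection{Entropy and bodies}

If $T$ is a body and $Y$ is a body in a subspace, with Haar measure $\vol'$ on that subspace, then
\begin{equation}\label{eq:vol}
\frac{\vol(T+Y)}{\vol(T)}\asymp\frac{\vol'(Y)}{\vol'(T\cap Y)}.
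\end{equation}
Indeed, by the usual packing and covering argument, both sides are comparable to the size of a maximal subset of $Y$ whose nonzero differences avoid $T$.

We attach a partition $\cP_T$ of $\g$ to each body $T$. Run through a fixed dense sequence in $\g$, keeping a point if its differences with the points already kept avoid $T$. Assign each $v\in\g$ to the first kept point in $v+T$. This partition depends measurably on $T$, and each cell lies in a translate of $T$. By packing, a translate of a body $T'$ meets $O(\vol(T+T')/\vol(T))$ cells.

For the rest of this section let $v$ be a bounded random element of $\g$, and let $y$ be another random variable. Write $\cP_T(v)$ for the cell containing $v$, and put
\[ \Phi(T)=\sH(\cP_T(v)\mid y)+\log\vol(T). \]

\begin{lem}\label{lem:phi}
For any bodies $T$ and $T'$,
\begin{enumerate}
\item $\Phi(T')\leq\Phi(T)+\log\big(\vol(T+T')/\vol(T)\big)+O(1)$,
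\item $\Phi(T\cap T')+\Phi(T+T')\leq\Phi(T)+\Phi(T')+O(1)$.
\end{enumerate}
In particular $\Phi(T')\leq\Phi(T)+O(1)$ if $T'\subset kT$ with $k=O(1)$.
\end{lem}

\begin{proof}
A cell of $\cP_T$ meets $O(\vol(T+T')/\vol(T'))$ cells of $\cP_{T'}$, which gives (i). Let $c,c',c_+,c_\cap$ be the cells of $v$ for $T,T',T+T',T\cap T'$. Then
\[ \sH(c,c',c_+\mid y)+\sH(c_+\mid y)\leq\sH(c,c_+\mid y)+\sH(c',c_+\mid y). \]
Each of $c$ and $c'$ determines $c_+$ up to $O(1)$ choices. Together they determine $c_\cap$ up to $O(1)$ choices, since $c\cap c'$ lies in a translate of $2(T\cap T')$. Now (ii) follows from \eqref{eq:vol}.
\end{proof}

\subsection{One scale}

For a subspace $F\subset\g$ and an integer $j$ put
\[ Z_j(F)=(B_j\cap F)+B_{j+1},\qquad e_j(F)=\Phi(B_j)-\Phi(Z_j(F)). \]
This measures how far $v$ is from being uniform modulo $F$ between the scales $B_j$ and $B_{j+1}$. By Lemma \ref{lem:phi}(i),
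\begin{equation}\label{eq:e}
-O(1)\leq e_j(F)\leq e_j(0)+O(1)\leq O(\log|\tau|).
\end{equation}
The following inequality is of Brascamp--Lieb type; compare \cite{BCCT}.

\begin{lem}\label{lem:onescale}
Let $\eta>0$. If $|\tau|$ is large enough in terms of $\eta$, then for all $j$ and all $(v,y)$,
\[ \sum_{i=0}^{2b-1}\int e_j(F_i(u))\,d\lambda(u)\leq(b-1)e_j(0)+\eta\log|\tau| . \]
\end{lem}

\begin{proof}
We have $Z_j(F\cap F')\subset Z_j(F)\cap Z_j(F')$. Also $Z_j(F+F')$ lies in the dilate of $Z_j(F)+Z_j(F')$ by a scalar depending only on $F$ and $F'$. So Lemma \ref{lem:phi} gives
\[ e_j(F)+e_j(F')\leq e_j(F\cap F')+e_j(F+F')+C(F,F'). \]
Fix $r$. Since $e_j(\g)=O(1)$, Lemma \ref{lem:uncross} and \eqref{eq:e} show that for almost every $(u_1,\dots,u_r)$,
\[ \frac1r\sum_{k=1}^r\sum_{i=0}^{2b-1}e_j(F_i(u_k))-(b-1)e_j(0)\leq O(r^{-1/2}\log|\tau|)+C(u_1,\dots,u_r). \]
The last constant is independent of $\tau$, $j$ and $(v,y)$, and the left side is always $O(\log|\tau|)$.

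Suppose that the lemma fails along a sequence of choices with $|\tau|\to\infty$. Divide by $\log|\tau|$ and integrate over $U_1^r$. Fatou's lemma gives $\eta\leq O(r^{-1/2})$, which is false for large $r$.
\end{proof}

\subsection{Averaging over scales}

The different members of the flag act at different scales. We bring them together by averaging, as in the method of local entropy averages \cite{HS}. Given integers $R$ and $j\geq R+b$, and $u\in U_1$, put
\[ T_j=\Ad(a^{-1})B_j+(B_R\cap\uu),\qquad T_j(u)=\Ad(u^{-1})T_j . \]
Note that $\vol(T_j(u))=\vol(T_j)$.

\begin{prop}\label{prop:linear}
Let $\eta>0$. If $N$ and $|\tau|$ are large enough in terms of $\eta$, then for all $R$ and all $(v,y)$, with $J=\{R+b+1,\dots,R+b+N\}$,
\[ \frac1N\sum_{j\in J}\int\Phi(T_j(u))\,d\lambda(u)\geq\frac1N\sum_{j\in J}\Phi(B_{j-1})-\eta\log|\tau| . \]
\end{prop}

\begin{proof}
Fix $j\in J$ and $u\in U_1$. For $0\leq i\leq2b$ let
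\[ M_i=B_{j-b+i}+\sum_{0\leq k<i}\big(B_{j-b+k}\cap F_k(u)\big). \]
We have $\Ad(a^{-1})B_j=\bigoplus_w(B_{j+w}\cap\g_w)$, and $\uu$ is graded. So $B_{j-b+k}\cap F_k\subset T_j$ for $0\leq k\leq2b$, and hence $M_{2b}\subset(4b+2)T_j(u)$.

For $i<2b$ and $l=j-b+i$ we have
\[ Z_l(F_i(u))\subset2(M_{i+1}\cap B_l),\qquad M_i\subset M_{i+1}+B_l . \]
Lemma \ref{lem:phi} therefore gives $\Phi(M_{i+1})\geq\Phi(M_i)-e_l(F_i(u))-O(1)$. As $M_0=B_{j-b}$, it follows that
\begin{align*}
\Phi(T_j(u))&\geq\Phi(B_{j-b})-\sum_{i=0}^{2b-1}e_{j-b+i}(F_i(u))-O(1)\\
&=\Phi(B_{j-1})+\sum_{i=0}^{b-2}e_{j-b+i}(0)-\sum_{i=0}^{2b-1}e_{j-b+i}(F_i(u))-O(1).
\end{align*}
Average over $j\in J$ and integrate over $u$. By \eqref{eq:e}, replacing each subscript $j-b+i$ by $j$ changes the result by $O(N^{-1}\log|\tau|)$. Now apply Lemma \ref{lem:onescale} with $\eta/2$.
\end{proof}

\section{Proof of Proposition \ref{prop:tool}: entropy in the homogeneous space}\label{sec:space}

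Fix an analytic chart $\psi$ from a neighbourhood of $0$ in $\g$ to a neighbourhood of $1$ in $G(K)$, with $\psi(0)=1$ and derivative the identity, which maps $\uu$ into $U^+(K)$. Normalise $\vol$ to agree with Haar measure at the origin.

Fix $\eta>0$, and then $N$ and $\tau$ as in Proposition \ref{prop:linear}. Put $R'=R+2b+N+1$. We take $R$ large in terms of $N$ and $\tau$. The errors in linearising the group operations are quadratic, so for $v,v'\in30B_R$ and $g\in U_1\cup\{a\}$ we then have
\begin{equation}\label{eq:chart}
\psi(v)\psi(v')\in\psi(v+v'+B_{R'}),\qquad g^{-1}\psi(v)g\in\psi\big(\Ad(g^{-1})v+B_{R'}\big).
\end{equation}
Moreover $\psi$ changes volumes in $30B_R$ by a factor of at most $2$.

Let $\xi_j$ be the image under $\psi$ of a uniform element of $B_j$, independent of all other random variables. For a compactly supported random point $x\in X$ put
\[ \cE_R(x)=\frac1N\sum_{j=R+b}^{R+b+N-1}h(\xi_jx). \]\subsection{Passing to the Lie algebra}

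The next lemma uses a random base point in place of a chart on $X$. For this reason the cusps cause no difficulty.

\begin{lem}\label{lem:local}
Let $x\in X$, $u\in U_1$ and $\xi\in G(K)$ be jointly distributed, with $x$ compactly supported. Let $T=T(u)$ be a measurable family of bodies of constant volume with $B_{R'}\subset T\subset4B_R$. Suppose that $\xi\in\psi(4T)$ and that $\xi$ has uniformly bounded conditional density given $(x,u)$. Let $v$ be uniform in $B_R$ and independent of $(x,u,\xi)$, and put $y=\psi(v)^{-1}x$. Then
\[ h(\xi x\mid u)-h(y\mid u)+\log\vol(B_R)-\sH(\cP_T(v)\mid y,u) \]
lies between $h(\xi\mid x,u)-O(1)$ and $\log\vol(T)+O(1)$.
\end{lem}

\begin{proof}
Put $g=\xi\psi(v)$, so that $\xi x=gy$. By \eqref{eq:chart} we have $g\in\psi(v+5T)$. Given $u$, the pair $(g,\xi x)$ has bounded density and compact support, so the entropies below are finite. The map $(g,y)\mapsto(g,gy)$ preserves the product of Haar measure and $m$. The chain rule therefore gives
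\[ h(y\mid u)+h(g\mid y,u)=h(\xi x\mid u)+h(g\mid\xi x,u). \]

We have $h(g\mid\xi x,u)=\log\vol(B_R)+O(1)$. The upper bound comes from the support of $g$, and the lower bound from conditioning further on $(\xi,x)$.

Let $c=\cP_T(v)$. The pair $(g,u)$ determines $c$ up to $O(1)$ choices, so
\[ h(g\mid y,u)=\sH(c\mid y,u)+h(g\mid c,y,u)+O(1). \]
Given $c$ and $u$, the element $g$ lies in a set of measure $O(\vol(T))$. Hence
\[ \log\vol(T)+O(1)\geq h(g\mid c,y,u)\geq h(g\mid v,y,u)=h(\xi\mid x,u). \]
Combining these statements proves the lemma.
\end{proof}

\subsection{One step of the walk}

Let $\lambda_R$ be the image under $\psi$ of the uniform measure on $B_R\cap\uu$. A step of the walk is $x\mapsto awux$, where $(u,w)$ has law $\lambda\otimes\lambda_R$. We shall condition the walk on a rare event, so we must allow the step to deviate from this law and to depend on $x$.

\begin{prop}\label{prop:step}
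If $|\tau|$ is large enough in terms of $\eta$, there is $A=A(N,\tau)\geq1$ such that the following holds for all large $R$. Let $(x,u,w)$ be jointly distributed, with $x$ compactly supported, and suppose that
\[ \iota=D\big(\mathrm{law}(x,u,w)\,\big\|\,\mathrm{law}(x)\otimes\lambda\otimes\lambda_R\big)<\infty . \]
Then
\[ \cE_{R+1}(awux)\geq\cE_R(x)-2\eta\log|\tau|-A\iota . \]
\end{prop}

\begin{proof}
Take $v$ uniform in $B_R$ and independent of everything else, put $y=\psi(v)^{-1}x$, and form $\Phi$ from $(v,y)$. Put $h_0=h(y)-\log\vol(B_R)$, and let $j\in J$. Lemma \ref{lem:local}, with a constant in place of $u$, gives
\begin{equation}\label{eq:before}
h(\xi_{j-1}x)=h_0+\Phi(B_{j-1})+O(1).
\end{equation}
We claim that
\begin{equation}\label{eq:after}
h(\xi_jawux)\geq h_0+\int\Phi(T_j(u))\,d\lambda(u)-A\iota-O(1).
\end{equation}
The result follows from \eqref{eq:before}, \eqref{eq:after} and Proposition \ref{prop:linear}, since $O(1)\leq\eta\log|\tau|$ for large $|\tau|$.

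To prove the claim, put $\xi=u^{-1}(a^{-1}\xi_ja)wu$. Conditioning does not increase entropy and $m$ is invariant, so
\[ h(\xi_jawux)=h(au\xi x)\geq h(\xi x\mid u). \]
Let $T'=\Ad(a^{-1})B_j$. Both $T'$ and $T_j(u)$ lie between $B_{R'}$ and $4B_R$. By \eqref{eq:chart} we have $a^{-1}\xi_ja\in\psi(2T')$ and $\xi\in\psi(4T_j(u))$.

The element $a^{-1}\xi_ja$ has density $O(1/\vol(T'))$. Suppose for the moment that $w$ has law $\lambda_R$. If $gw^{-1}\in\psi(2T')$ then $\psi^{-1}(w)\in\psi^{-1}(g)+3T'$. For fixed $g$ this has probability $O(\vol(T')/\vol(T_j))$, by \eqref{eq:vol} with $Y=B_R\cap\uu$. So for each fixed $u$ the element $\xi$ has density $O(1/\vol(T_j))$.

In general, the law of $w$ given $(x,u)$ has mean relative entropy at most $\iota$ with respect to $\lambda_R$. Data processing then yields $h(\xi\mid x,u)\geq\log\vol(T_j)-\iota-O(1)$. Put $c=\cP_{T_j(u)}(v)$. By Lemma \ref{lem:local},
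\begin{equation}\label{eq:mid}
h(\xi x\mid u)\geq h_0-I(u;y)+\sH(c\mid y,u)+\log\vol(T_j)-\iota-O(1).
\end{equation}

It remains to make $u$ independent of $(v,y)$. Let $\zeta(v,y,u)\geq0$ be minus the logarithm of the mass of the cell $c$ under the law of $v$ given $y$ alone. Write $\mathbb E$ for the actual expectation, and $\mathbb E_0$ for expectation under $\mathrm{law}(v,y)\otimes\lambda$. The actual law of $(v,y,u)$ has relative entropy at most $\iota$ with respect to this product. In particular $I(u;y)+I(u;v\mid y)\leq\iota$. Data processing gives the first of the two relations
\[ \sH(c\mid y,u)\geq\mathbb E\zeta-I(u;v\mid y),\qquad\mathbb E_0\zeta+\log\vol(T_j)=\int\Phi(T_j(u))\,d\lambda(u), \]
and the second is the definition of $\Phi$.

There is $A_0=A_0(N,\tau)$ such that $B_R$ meets at most $e^{A_0}$ cells of $\cP_{T_j(u)}$. Under the product law, the event $\zeta>A_0+s$ therefore has probability at most $e^{-s}$. Together with Pinsker's inequality, this gives
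\[ \mathbb E\zeta\geq\mathbb E\min(\zeta,A_0)\geq\mathbb E_0\min(\zeta,A_0)-A_0\sqrt\iota\geq\mathbb E_0\zeta-2-A_0^2\iota . \]
Substituting in \eqref{eq:mid} proves \eqref{eq:after} with $A=A_0^2+2$.
\end{proof}

\subsection{Conclusion}

Let $U_0$ be a compact neighbourhood of $1$ contained in the interior of $U_1$. Finitely many right translates of $U_0$ cover $Q$, so it suffices to prove Proposition \ref{prop:tool} for $Q=U_0$. Fix $\tau$, and then $R$, sufficiently large. The constants $C$ below may depend on these choices.

Given $t$, let $n\geq1$ be minimal with $|t|\leq|\tau|^{dn}$. Then $\delta(t)=\delta(t_0)a^n$ with $|\tau|^{-d}\leq|t_0|\leq1$. Put $E'=\delta(t_0)^{-1}E$.

Let $(u_k,w_k)$, for $1\leq k\leq n$, be independent with laws $\lambda\otimes\lambda_{R+k-1}$. Put $x_0=x$ and $x_k=aw_ku_kx_{k-1}$. Then $x_n=a^ngu_1x$, where
\[ g=(a^{1-n}w_nu_na^{n-1})\cdots(a^{-1}w_2u_2a)\,w_1\in U^+(K) \]
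is independent of $u_1$. By \eqref{eq:contract} we have $\|g-1\|\ll|\tau|^{-1}$, so $g^{-1}U_0\subset U_1$ for large $|\tau|$. The law of $gu_1$ thus agrees with $\lambda$ on $U_0$. If $\pi$ is the probability that $x_n\in E'$, it follows that
\[ \lambda\{u\in U_0:\delta(t)ux\in E\}\leq\pi . \]

We may assume that $\pi>0$. Condition the walk on the event $x_n\in E'$. The conditioned law of the steps has relative entropy $-\log\pi$ with respect to the original law. Let $\iota_k$ be the quantity $\iota$ of Proposition \ref{prop:step} for the conditioned triple $(x_{k-1},u_k,w_k)$, with $R+k-1$ in place of $R$. As $x_{k-1}$ is a function of the earlier steps, the chain rule and convexity of relative entropy give $\sum_k\iota_k\leq-\log\pi$. Applying the proposition $n$ times, we obtain
\[ \cE_{R+n}(x_n)\geq\cE_R(x)-2\eta n\log|\tau|+A\log\pi . \]

By \eqref{eq:density} we have $\cE_R(x)\geq-\log(C\hgt(x))$. For $j\geq R+n$, the conditioned point $\xi_jx_n$ lies in $\psi(B_j)E'$. Since $R$ is large,
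\[ \delta(t_0)\psi(B_j)E'\subset\Omega(|\tau|^{-n})E\subset\Omega(|t|^{-1/d})E . \]
Hence $\cE_{R+n}(x_n)\leq\log m\big(\Omega(|t|^{-1/d})E\big)$. Finally, $|\tau|^{2\eta n}\leq C|t|^\eta$ because $d\geq2$. Altogether
\[ \pi^A\leq C\,|t|^\eta\,\hgt(x)\;m\big(\Omega(|t|^{-1/d})E\big). \]
This is Proposition \ref{prop:tool} with $\theta=1/A$, and the proof of Theorem \ref{main} is complete. \qed

\end{document}
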